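\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sch}{\mathscr S}
\newcommand{\Ca}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\db}{\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{$\db$-problem}
\numberwithin{equation}{section}

\title{Blow-up rates for the focusing Davey--Stewartson II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the blow-up rates of Schwartz class solutions of the focusing Davey--Stewartson II equation with less than twice the mass of the lump. Given any smooth complex-valued function $\lambda$ that vanishes at time $T$ and not before, we construct such a solution for which, when $t<T$ is close to $T$,
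\[
q(0,t)=\frac1{\lambda(t)},\qquad q(z,t)=\frac{\overline{\lambda(t)}}{|z|^2+|\lambda(t)|^2}+O(1).
\]
Conversely, every Schwartz class blow-up solution in this mass range has this form, up to a smooth motion of the center. In particular,
\begin{itemize}
\item[(i)] the rate $(T-t)^{-\nu}$ occurs if and only if $\nu$ is a positive integer,
\item[(ii)] blow-up can be faster than any prescribed function of $t$,
\item[(iii)] the phase of the collapsing lump need not converge.
\end{itemize}
In this class, the profile conjectured by Klein and Stoilov is therefore correct, but the conjectured rate is not universal.
\end{abstract}

\maketitle

\section{Introduction}

The focusing Davey--Stewartson II (DS II) equation is
\begin{equation}\label{DS}
iq_t+q_{xx}-q_{yy}+8q\,\Delta^{-1}(\partial_x^2-\partial_y^2)|q|^2=0,
\end{equation}
where $q=q(z,t)$ is complex-valued and $z=x+iy\in\C$. The mass $\|q(\cdot,t)\|_{L^2}^2$ is conserved, and it is invariant under the scaling symmetry $q\mapsto rq(rz,r^2t)$. We ask at which rates a smooth, rapidly decaying solution can become unbounded.

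The Davey--Stewartson systems arose in the theory of water waves \cite{DS}. Equation \eqref{DS} is an integrable case, whose inverse scattering transform is a $\db$-problem \cite{FA,BC,Sung}. It is locally well-posed in $L^2$, and small solutions are global \cite{GS}. For the defocusing sign, all $L^2$ solutions are global \cite{NRT}; see also \cite{Perry}. For the focusing sign the $\db$-problem can have exceptional points \cite{LV,Perry2}, and there are stationary solutions of mass $\pi$, called lumps \cite{APP}:
\[
Q_\lambda(z)=\frac{\bar\lambda}{|z|^2+|\lambda|^2},\qquad\lambda\in\C\setminus\{0\}.
\]

Ozawa \cite{Oz} applied the pseudo-conformal symmetry to a lump and obtained an $L^2$ solution, not in $H^1$, that blows up at the rate $(T-t)^{-1}$. Whether this behavior is typical was asked in \cite{KMR}; see also \cite{KSa}. On the basis of numerical experiments, Klein and Stoilov \cite{KS} conjectured that blow-up from smooth localized data with a single maximum is always of this kind: the solution is a rescaled lump plus a bounded remainder, and the scale is proportional to $T-t$.

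The closest rigorous results that we know of are Taimanov's explicit solutions \cite{Ta}; see also \cite{HT}. They are given by $q=i(zf_z-f)/(|z|^2+|f|^2)$, where $f$ is holomorphic in $z$ and solves a free Schr\"odinger equation. If $f$ is a polynomial of degree $n\ge2$, they decay algebraically and have mass $n\pi$, and $1/q(0,t)$ is a polynomial in $t$. A multiple root of this polynomial already gives a higher integer rate. These examples leave open what happens for rapidly decaying data or near the mass of the lump, whether rates other than integer powers exist, and whether there is any upper bound on the rate. We work in the following class.

\begin{definition}
Let $I$ be an interval and $\Sch=\Sch(\C)$ the Schwartz space. A \emph{Schwartz class solution on $\C\times I$} is a solution $q\in C^\infty(I;\Sch)$ of \eqref{DS}. If $I=[T_0,T)$ with $T<\infty$, we say that $q$ \emph{blows up at $T$} if it does not extend to a Schwartz class solution on $\C\times[T_0,T]$.
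\end{definition}

Such solutions are determined by their initial data. Indeed, the potential multiplying $q$ in \eqref{DS} is real and $\Delta^{-1}(\partial_x^2-\partial_y^2)$ is bounded on $L^2$, so Gronwall's inequality applies to the $L^2$ norm of the difference of two solutions.

More is known about rates for other critical equations. For the mass-critical nonlinear Schr\"odinger equation, negative energy solutions near the ground state obey the log-log law \cite{MR}. For energy-critical wave maps there is a continuum of rates at finite regularity \cite{KST}, and the rate can be selected through the radiation \cite{JLR}. For the Calogero--Sutherland derivative NLS, finite-gap solutions have quantized rates \cite{CL}.

Our method starts from an idea of Charlier \cite{Ch}, who constructed blow-up solutions of the ``bad'' Boussinesq equation. He prescribes special scattering data for which the inverse problem is solved, uniformly up to the blow-up time, by a Neumann series controlled by an $L^1$ norm. The tail of the data then sets the rate through the first term of the series. We carry this idea over to the $\db$-problem for \eqref{DS}, and we sum the series in a Banach algebra of functions of time. This allows us to prescribe the value of the solution at the blow-up point exactly. Theorem \ref{thm:A} shows that every smooth function is the scale of a collapsing lump. Theorem \ref{thm:B} shows that nothing else happens when the mass is less than $2\pi$.

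\section{Main results}

Call a function $\lambda:[T_0,T]\to\C$ \emph{admissible} if it is $C^\infty$ on the closed interval, $\lambda(T)=0$, and $\lambda(t)\ne0$ for $t<T$.

\begin{theorem}\label{thm:A}
Let $T>0$, $\epsilon>0$, and let $\lambda:[0,T]\to\C$ be admissible. There exist $T_0\in[0,T)$, $C>0$ and a Schwartz class solution $q$ on $\C\times[T_0,T)$, even in $z$ and of mass less than $\pi+\epsilon$, such that
\begin{equation}\label{eq:A}
q(0,t)=\frac1{\lambda(t)},\qquad |q(z,t)-Q_{\lambda(t)}(z)|\le C,\qquad z\in\C,\ t\in[T_0,T).
\end{equation}
If $\lambda$ is replaced by $c\lambda$ with $c>0$ small enough, then one can take $T_0=0$.
\end{theorem}

The converse needs no symmetry and no spectral assumption.

\begin{theorem}\label{thm:B}
Let $q$ be a Schwartz class solution on $\C\times[0,T)$ that blows up at $T$ and has mass less than $2\pi$. There exist $T_0\in[0,T)$, $C>0$, a smooth function $\xi:[T_0,T]\to\C$ and an admissible function $\lambda:[T_0,T]\to\C$ such that
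\begin{equation}\label{eq:B}
q(\xi(t),t)=\frac1{\lambda(t)},\qquad |q(z,t)-Q_{\lambda(t)}(z-\xi(t))|\le C,\qquad z\in\C,\ t\in[T_0,T).
\end{equation}
If $q$ is even in $z$, then $\xi\equiv0$.
\end{theorem}

\begin{remark}
For even blow-up solutions of mass less than $2\pi$, the germs at $T$ of the function $1/q(0,t)$ are thus exactly the admissible germs. The constant $\pi$ in Theorem \ref{thm:A} cannot be lowered, because \eqref{eq:B} concentrates the mass $\pi$ at one point.
\end{remark}

\begin{corollary}\label{cor}
Among Schwartz class solutions of mass less than $2\pi$ that blow up at $T$, the following hold.
\begin{enumerate}[\upshape(i)]
\item Either $(T-t)^n\|q(\cdot,t)\|_{L^\infty}$ has a limit in $(0,\infty)$ for some integer $n\ge1$, or it tends to $\infty$ for every $n$. Every integer $n\ge1$ and every value of the limit occur.
\item For each continuous $\Gamma:[0,T)\to(0,\infty)$, there is a solution on $\C\times[0,T)$ with $|q(0,t)|\ge\Gamma(t)$ for all $t$.
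\item There are solutions that blow up at $z=0$ and for which $q(0,t)/|q(0,t)|$ has no limit as $t\to T$.
\end{enumerate}
\end{corollary}

For $t$ close to $T$, the solutions of Theorem \ref{thm:A} have a single global maximum of $|q(\cdot,t)|$; see Remark \ref{rem:max}. The rate conjectured in \cite{KS} therefore fails even for Schwartz data with almost the mass of the lump. This is compatible with the numerical evidence, since that rate is the nondegenerate case $\lambda'(T)\ne0$.

\subsection*{Conclusion and open problems}
The two theorems describe all possible scales and phases of the collapsing lump below twice the lump mass. They do not answer the following questions.
\begin{enumerate}
\item For larger mass, can several lumps collapse at the same time with independently prescribed scales?
\item Which curves $\xi(t)$ can accompany a given $\lambda(t)$ in \eqref{eq:B}?
\item Which rates occur for solutions that are only in $H^1$?
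\end{enumerate}

\subsection*{Outline}
Section \ref{sec:IST} recalls the inverse scattering transform and shows that an exceptional point produces a collapsing lump. Section \ref{sec:design}, the main part of the paper, constructs scattering data from a given function of time. Theorem \ref{thm:A} is proved in Section \ref{sec:A}, and Theorem \ref{thm:B} and Corollary \ref{cor} in Section \ref{sec:B}.

\section{Inverse scattering}\label{sec:IST}

The material of Subsection \ref{sub:back} is classical \cite{FA,BC,Sung}, and our conventions are close to those of \cite{NRT}. We include proofs because we need large focusing potentials. Subsection \ref{sub:heur} explains the construction informally, and Subsection \ref{sub:mod} treats exceptional points.

\subsection{Background}\label{sub:back}
Write the quaternions as $\HH=\C\oplus j\C$, with $j^2=-1$ and $j\alpha=\bar\alpha j$ for $\alpha\in\C$. The components of $\phi\in\HH$ are defined by $\phi=\phi_1+j\phi_2$. The operators $\partial,\db$ act in the variable $k\in\C$ unless they carry a subscript, and the $i$ in their definition multiplies from the left. Integrals $dk$, $dz$ are with respect to area. For a complex-valued potential $p$, consider
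\begin{equation}\label{dirac}
\db\phi=pj\phi,\qquad\text{that is,}\qquad \db\phi_1=-p\phi_2,\quad\partial\phi_2=\bar p\phi_1 .
\end{equation}
Solutions can be multiplied on the right by constant quaternions. Set
\[
e_z(k)=e^{i(kz+\bar k\bar z)},\qquad p_z=e_{-z}p .
\]
Then $\mu$ solves \eqref{dirac} with potential $p_z$ if and only if $e^{ikz}\mu$ solves it with potential $p$.

\begin{problem}\label{prob}
Given $p\in\Sch$ and $z\in\C$, find a continuous $\mu:\C\to\HH$ such that
\begin{enumerate}[(a)]
\item $\db\mu=p_zj\mu$,
\item $\mu(k)\to1$ as $k\to\infty$.
\end{enumerate}
\end{problem}

Let $\Ca g(k)=\frac1\pi\int(k-k')^{-1}g(k')\,dk'$, let $\bar\Ca$ have the conjugate kernel, and put $K_z\phi=\Ca[p_zj\phi]$. This is a compact operator on the space $C_b$ of bounded continuous functions $\C\to\HH$. By Liouville's theorem, the bounded solutions of (a) are the solutions of $\phi=\phi(\infty)+K_z\phi$. They are smooth with bounded derivatives, so $p_zj\phi$ is a Schwartz function. Hence
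\begin{equation}\label{exp}
\phi(k)\sim\phi(\infty)+\sum_{n\ge0}k^{-n-1}\frac1\pi\int k'^{\,n}p_zj\phi\,dk',\qquad k\to\infty,
\end{equation}
and the expansion can be differentiated termwise.

We call $z$ an \emph{exceptional point} of $p$ if $\phi=K_z\phi$ has a nonzero solution, called a \emph{zero mode}. For other $z$, Problem \ref{prob} has a unique solution $\mu$, and every bounded solution of (a) equals $\mu\,\phi(\infty)$. We then define
\begin{equation}\label{R}
E(z)=\frac1\pi\int p_zj\mu\,dk,\qquad \mathcal Rp(z)=-iE_2(z)=-\frac i\pi\int e_z\bar p\,\mu_1\,dk .
\end{equation}
If $p$ is even, the map $\phi(k)\mapsto\phi_1(-k)-j\phi_2(-k)$ exchanges the potentials $p_z$ and $p_{-z}$. In that case the set of exceptional points is symmetric about $0$, and $\mathcal Rp$ is even.

\begin{lemma}\label{lem:osc}
Let $p\in\Sch$, and let $\Phi_n$ be real functions such that $e^{i\Phi_n}\to0$ weak-$*$ in $L^\infty$. Then the operators $K_n\phi=\Ca[e^{i\Phi_n}pj\phi]$ tend to $0$ strongly on $C_b$, and $\|K_n^2\|\to0$.
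\end{lemma}
\begin{proof}
The set $\{\Ca g:|g|\le|p|\}$ is bounded, equicontinuous and uniformly small at infinity, so it is relatively compact in $C_b$. It contains the image of the unit ball under each $K_n$. For fixed $\phi$ we have $K_n\phi\to0$ pointwise, hence uniformly. The $K_n$ are uniformly bounded, so they tend to $0$ uniformly on the above set.
\end{proof}

Let $\Omega(k)=2(k^2+\bar k^2)$.

\begin{proposition}\label{prop:IST}
Let $s\in\Sch$, $p=e^{it\Omega}s$ and $q(\cdot,t)=\mathcal Rp$. Let $\mathcal E$ be the set of $(z,t)$ such that $z$ is an exceptional point of $p$.
\begin{enumerate}[\upshape(a)]
\item The set $\mathcal E\cap\{|t|\le\tau\}$ is compact for each $\tau$. The function $q$ is smooth outside $\mathcal E$, and all its derivatives decrease rapidly as $z\to\infty$, locally uniformly in $t$.
\item If $\mathcal E$ does not meet $\C\times I$, then $q$ is a Schwartz class solution on $\C\times I$ of mass $\|s\|_{L^2}^2$, and $E_1=i\Ca[|q|^2]$ there.
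\item If $s$ has no exceptional point and $q_0=\mathcal Rs$, then for each $k$, Problem \ref{prob} with potential $q_0$ and parameter $k$ has a solution $\hat\mu$. It satisfies $s(k)=-\frac i\pi\int e_k\bar q_0\hat\mu_1\,dz$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The operator $K_z$ is smooth in $(z,t)$ in norm, and each of its derivatives is uniformly bounded. So $\mathcal E$ is closed, and $\mu$ and $q$ are smooth outside it. Let $t$ range over a bounded interval. Lemma \ref{lem:osc} and the Riemann--Lebesgue lemma show that $(I-K_z)^{-1}=(I+K_z)(I-K_z^2)^{-1}$ exists and is uniformly bounded for large $|z|$. They also show that $\mu\to1$ as $z\to\infty$, uniformly in $k$. It follows that all $(z,t)$-derivatives of $\mu$ and $q$ are bounded for large $|z|$.

Put $\nu=e_{-z}\mu_2$. Then
\[
\mu_1=1-\Ca[p\nu],\qquad\nu=e_{-z}\bar\Ca[e_z\bar p\mu_1].
\]
Both $\Ca$ and $e_{-z}\bar\Ca e_z$ are convolution operators. So if $\partial^m$ is any derivative in $k$, then $(I-K_z)(\partial^m\mu_1+je_z\partial^m\nu)$ is bounded in terms of lower derivatives of $\mu_1$ and $\nu$. By induction, all $k$-derivatives of $\mu_1$ and $\nu$ are bounded uniformly for large $|z|$. Integration by parts in \eqref{R} shows that $q$ decreases rapidly. Its derivatives are bounded, so they decrease rapidly by interpolation.

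(b), (c) Let $\theta=kz-2k^2t$. The function $\Psi=e^{i\theta}\mu$ has components $e^{i\theta}\mu_1$ and $e^{-i\bar\theta}\mu_2$, and it solves \eqref{dirac} with the fixed potential $s$. Applying to both components either of the operators
\[
\db_z,\qquad L=\partial_t-2i\partial_z^2+2i\db_z^2
\]
gives another solution. After multiplication by $e^{-i\theta}$, these two solutions are
\[
\db_z\mu_1+j(\db_z-i\bar k)\mu_2,\qquad (L+4k\partial_z)\mu_1+j(L+4\bar k\db_z)\mu_2 .
\]
By \eqref{exp}, $\mu_1=1+E_1/k+\cdots$ and $\mu_2=iq/\bar k+F/\bar k^2+\cdots$ for some $F(z,t)$, and these expansions can be differentiated in $(z,t)$. So the two solutions are bounded, with limits $jq$ and $4\partial_zE_1+j\,4i\db_zq$ at infinity. They equal $\mu$ times these limits, which gives
\begin{gather}
\db_z\mu_1=-q\bar\mu_2,\qquad(\db_z-i\bar k)\mu_2=q\bar\mu_1,\label{lax1}\\
(L+4\bar k\db_z)\mu_2=4(\partial_zE_1)\mu_2+4i(\db_zq)\bar\mu_1.\label{lax2}
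\end{gather}
The terms of order $|k|^{-1}$ in \eqref{lax1} give $\db_zE_1=i|q|^2$ and $F=\db_zq+iq\bar E_1$. Those in \eqref{lax2} give $iLq+4\db_zF=4iq\,\partial_zE_1+4i(\db_zq)\bar E_1$. Eliminating $F$,
\[
iq_t+2(\partial_z^2+\db_z^2)q+4iq\big(\overline{\partial_zE_1}-\partial_zE_1\big)=0 .
\]
Suppose there is no exceptional point at time $t$. Since $\mu_2\to0$ as $z\to\infty$, also $E_1\to0$. Hence $E_1=i\Ca[|q|^2]$, and the last equation is \eqref{DS}.

At such a time, \eqref{lax1} says that $\hat\mu=\mu_1+j\bar\nu$ solves Problem \ref{prob} in the variable $z$, with potential $q$ and parameter $k$. By \eqref{exp}, $\bar z\bar\nu\to\frac1\pi\int e_k\bar q\mu_1\,dz$ as $z\to\infty$. On the other hand, $(\partial+iz)\nu=\bar p\mu_1$, and the bounds on $k$-derivatives give $\partial\nu=O(|z|^{-1})$. Thus $iz\nu\to\bar p$, and
\[
p(k)=-\frac i\pi\int e_k\bar q\mu_1\,dz .
\]
This proves (c). Multiplying by $\bar p$, integrating, and using Fubini's theorem and \eqref{R}, we get $\|p\|_{L^2}=\|q\|_{L^2}$.
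\end{proof}

\subsection{Heuristic discussion}\label{sub:heur}
Nothing in this subsection is used in the proofs. Take $z=0$ and even scattering data
\[
s(k)=a^{-1}s_*(k/a)+\sigma(k).
\]
Here the core $s_*$ is compactly supported and has a zero mode, $a$ is small, and the tail $\sigma$ is small and supported in $|k|\ge1$. If $u+jv$ solves \eqref{dirac} with $u\to\ell(t)$ and $v\sim1/\bar k$ at infinity, then $q(0,t)=-i/\ell(t)$.

As $a\to0$, the core acts like a pole at $k=0$. It creates the field $v\approx1/\bar k$. Because it is resonant, it also forces the part of $u$ that comes from outside to vanish at $k=0$. Keeping the first term of the Neumann series, we find
\begin{equation}\label{heur}
\ell(t)\approx-\frac1\pi\int\frac{\sigma(k)e^{it\Omega(k)}}{|k|^2}\,dk .
\end{equation}
The right-hand side can be any smooth function on a bounded time interval. This is the counterpart of the mechanism in \cite{Ch}.

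In \cite{Ch} the first term is the largest, and it suffices to bound the others. Here $\ell$ may vanish to infinite order, so the other terms must be cancelled exactly. We do this with the implicit function theorem, which requires that no term be less regular in $t$ than \eqref{heur}. One term, $\ell\int\bar\sigma e^{-it\Omega}dk$, loses a derivative. We remove it by giving $\sigma$ mean zero on each level curve of $\Omega$.

\subsection{A modified $\db$-problem}\label{sub:mod}
The next lemma is a form of B\"ar's inequality \cite{Bar} and of the quaternionic Pl\"ucker formula \cite{FLPP}. If $\phi$ solves \eqref{dirac}, define complex functions $\alpha$ and $\tilde p$ on $\{\phi\ne0\}$ by
\begin{equation}\label{ptilde}
\partial\phi=(\alpha-\tilde pj)\phi .
\end{equation}

\begin{lemma}\label{lem:pl}
Let $p$ be smooth with $p=O(|k|^{-2})$. Let $\phi\not\equiv0$ be a smooth solution of \eqref{dirac} with $\phi=O(|k|^{-n})$, $n\ge1$, and let $N$ be the number of its zeros. Then
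\[
\|p\|_{L^2}^2\ge\pi(n+N)+\int_{\{\phi\ne0\}}|\tilde p|^2dk .
\]
\end{lemma}
\begin{proof}
On $\{\phi\ne0\}$, equations \eqref{dirac} and \eqref{ptilde} give $\alpha=\partial\log|\phi|^2$. The identity $\db\partial\phi=\partial\db\phi$ reads
\begin{equation}\label{compat}
\db\alpha-(\db\tilde p)j+\alpha pj-\tilde pj(\alpha-\tilde pj)=(\partial p)j-|p|^2 .
\end{equation}
Its first component is $\db\alpha=|\tilde p|^2-|p|^2$. Hence
\[
G=\log|\phi|^2+\frac2\pi\int\log|k-k'|\,|p(k')|^2dk'
\]
satisfies $\Delta G=4|\tilde p|^2$ where $\phi\ne0$, and $G=-\infty$ where $\phi=0$. So $G$ is subharmonic on $\C$.

At a zero $k_0$ we have $G\le2\log|k-k_0|+O(1)$, so the Riesz measure $\frac1{2\pi}\Delta G$ has an atom of mass at least $2$. At infinity, $G\le(\frac2\pi\|p\|_{L^2}^2-2n)\log|k|+O(1)$, so the total Riesz mass is at most $\frac2\pi\|p\|_{L^2}^2-2n$. The inequality follows.
\end{proof}

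\begin{lemma}\label{lem:one}
Let $p\in\Sch$ with $\|p\|_{L^2}^2<2\pi$, and let $z_0$ be an exceptional point with zero mode $\phi$. Then
\begin{enumerate}[\upshape(a)]
\item $\int p_{z_0}j\phi\,dk\ne0$,
\item every bounded solution of \eqref{dirac} with potential $p_{z_0}$ is $\phi\gamma$ for some $\gamma\in\HH$,
\item $z_0$ is the only exceptional point of $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $p$ by $p_{z_0}$, we may assume $z_0=0$. By Lemma \ref{lem:pl}, $\phi$ has no zeros, $\phi$ is not $O(|k|^{-2})$, and $\|\tilde p\|_{L^2}^2<\pi$. So \eqref{exp} gives (a), as well as $\partial\phi\,\phi^{-1}=-k^{-1}+O(|k|^{-2})$. Thus $\alpha=O(|k|^{-1})$ and $\tilde p=O(|k|^{-2})$.

Let $\mu$ be a bounded solution with potential $p_z$, where either $z=0$ or $\mu$ is a zero mode. Put $\psi=e^{ikz}\mu$ and $\tilde\psi=\partial\psi-(\alpha-\tilde pj)\psi$. By \eqref{compat}, $\db\tilde\psi=\tilde pj\tilde\psi$. Therefore
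\[
e^{-ikz}\tilde\psi=\partial\mu+iz\mu-\alpha\mu+\tilde p_zj\mu
\]
solves \eqref{dirac} with potential $\tilde p_z$. It is $O(|k|^{-1})$, so it vanishes by Lemma \ref{lem:pl}. Thus $\psi$ satisfies both \eqref{dirac} and \eqref{ptilde}, and $\phi^{-1}\psi$ is a constant $\gamma$. This proves (b). If $z\ne0$, then $\mu=e^{-ikz}\phi\gamma$ is bounded only if $\gamma=0$, which proves (c).
\end{proof}

Near an exceptional point we normalize the coefficient of $k^{-1}$ in \eqref{exp} and leave the limit at infinity free. This is a Grushin problem in the sense of \cite{SZ}.

\begin{problem}\label{prob2}
Find $\phi\in C_b$ and $D\in\HH$ such that $\mathcal P(\phi,D)=(0,1)$, where
\[
\mathcal P(\phi,D)=\Big(\phi-K_z\phi-D,\ \frac1\pi\int p_zj\phi\,dk\Big).
\]
\end{problem}

\begin{proposition}\label{prop:profile}
Let $s\in\Sch$ with $\|s\|_{L^2}^2<2\pi$. Suppose that $p=e^{it\Omega}s$ has no exceptional point for $0\le t<T$ and has one for $t=T$. Then $q=\mathcal Rp$ satisfies \eqref{eq:B} for some $T_0<T$, some smooth $\xi$ and some admissible $\lambda$. If $s$ is even, then $\xi\equiv0$.
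\end{proposition}
\begin{proof}
Let $z_0$ be the exceptional point at time $T$. The operator $\mathcal P$ is a compact perturbation of the identity, and it is injective at $(z_0,T)$ by Lemma \ref{lem:one}(a),(b). So near $(z_0,T)$, Problem \ref{prob2} has a unique solution, which is smooth in $(z,t)$. At $(z_0,T)$ it is a normalized zero mode, so $D(z_0,T)=0$. At non-exceptional points, $D\ne0$ and $\mu=\phi D^{-1}$. Hence
\begin{equation}\label{qD}
E=D^{-1},\qquad q=\frac{iD_2}{|D|^2}.
\end{equation}

We claim that, near $(z_0,T)$,
\begin{equation}\label{gradD}
D_x=-i+O(|D|),\qquad D_y=1+O(|D|).
\end{equation}
The function $e^{ikz}\phi$ solves an equation that does not depend on $z$, so $ik\phi+\phi_x$ solves \eqref{dirac} with potential $p_z$. By \eqref{exp}, $\Theta=ik(\phi-D)+\phi_x$ is bounded, uniformly in $(z,t)$, and tends to $i+D_x$ as $k\to\infty$. Therefore
\[
\mathcal P(\Theta,i+D_x)=\big(\Ca[p_zj\,ik]\,D,\ \gamma\big),\qquad\gamma=\frac1\pi\int p_zj\Theta\,dk=O(1).
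\]
Since $\mathcal P$ is right $\HH$-linear,
\[
(\Theta,i+D_x)=\mathcal P^{-1}\big(\Ca[p_zj\,ik],0\big)D+(\phi,D)\gamma .
\]
This gives the first estimate in \eqref{gradD}. The second follows in the same way from $-k\phi+\phi_y$.

By \eqref{gradD} and the implicit function theorem, the equation $D_1(\xi(t),t)=0$ defines a smooth function $\xi$ near $t=T$, with $\xi(T)=z_0$. Define $\lambda$ by $\bar\lambda(t)=iD_2(\xi(t),t)$. By \eqref{qD}, $\lambda$ is admissible and $q(\xi(t),t)=1/\lambda(t)$. Put
\[
D^0=-i(z-\xi(t))+jD_2(\xi(t),t),\qquad\text{so that}\qquad|D^0|^2=|z-\xi|^2+|\lambda|^2 .
\]
On the segment from $\xi(t)$ to $z$ we have $|D|\le C|D^0(z,t)|$. Integrating \eqref{gradD} along this segment gives $D=D^0+O(|D^0|^2)$. So in a small neighborhood of $(z_0,T)$,
\[
D^{-1}-(D^0)^{-1}=D^{-1}(D^0-D)(D^0)^{-1}=O(1).
\]
The second component of this estimate is $q=Q_\lambda(z-\xi)+O(1)$. For $z$ outside a neighborhood of $z_0$, the function $q$ is bounded up to time $T$ by Lemma \ref{lem:one}(c) and Proposition \ref{prop:IST}(a), and so is $Q_\lambda(z-\xi)$. This proves \eqref{eq:B}.

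If $s$ is even, then $z_0=0$ by Lemma \ref{lem:one}(c). Moreover $q$ is even, so $E_1=i\Ca[|q|^2]$ vanishes at $z=0$. Hence $D_1(0,t)=0$ and $\xi\equiv0$.
\end{proof}

\begin{remark}\label{rem:max}
Since $D$ is smooth, \eqref{qD} and \eqref{gradD} show that $\lambda\,q(\xi+|\lambda|Z,t)\to(1+|Z|^2)^{-1}$ in $C^2_{\rm loc}$ as $t\to T$. Together with \eqref{eq:B}, this shows that $|q(\cdot,t)|$ has a single global maximum for $t$ close to $T$.
\end{remark}

\section{Analysis of the $\db$-problem}\label{sec:design}

This section is devoted to the following result.

\begin{proposition}\label{prop:design}
Let $T>0$, $0<\epsilon\le\pi$, and let $\mathcal B$ be a bounded subset of $\Sch(\R)$. There exists $c_0>0$ with the following property. For each $0<c\le c_0$ and $\ell\in c\mathcal B$ there is an even $s\in\Sch$, with $\|s\|_{L^2}^2<\pi+\epsilon$, such that for every $t\in[0,T]$ the system
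\begin{equation}\label{uv}
u=\ell(t)-\Ca[pv],\qquad v=\bar\Ca[\bar pu],\qquad\frac1\pi\int\bar pu\,dk=1,\qquad p=e^{it\Omega}s,
\end{equation}
has a bounded continuous solution $u,v:\C\to\C$.
\end{proposition}

We seek $u$ even and $v$ odd. For $g$ odd and $h$ even,
\begin{equation}\label{parity}
\Ca g(k)=\frac1\pi\int\frac{k'g(k')}{k^2-k'^2}\,dk',\qquad\bar\Ca h(k)=\frac1\pi\int\frac{\bar k\,h(k')}{\bar k^2-\bar k'^2}\,dk' .
\end{equation}
We first construct the core, then an algebra of functions of time, and then the tail. Let $\D$ be the closed unit disk.

\begin{lemma}\label{lem:core}
There is a real radial $s_*\in C^\infty(\C)$, supported in $\D$, with $\|s_*\|_{L^2}^2<\pi+\epsilon/2$ and with a zero mode $u_*+jv_*$ at $z=0$ such that $u_*$ is even, $v_*$ is odd and $\frac1\pi\int s_*u_*\,dk=1$.
\end{lemma}
\begin{proof}
Let $r=|k|$, and let $\vartheta(r)$ be smooth, equal to $0$ near $r=0$ and to $\pi/2$ for $r\ge1$. Define $R$ by $R'/R=-r^{-1}\sin^2\vartheta$ and $R(1)=1$, and set
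\[
s_*=\frac12\Big(\vartheta'+\frac{\sin\vartheta\cos\vartheta}r\Big),\qquad u_*=R\cos\vartheta,\qquad v_*=\frac kr\,R\sin\vartheta .
\]
Differentiation gives $\db u_*=-s_*v_*$ and $\partial v_*=s_*u_*$. For $r\ge1$ we have $u_*=0$ and $v_*=1/\bar k$, so the normalization follows from \eqref{exp}. With a dot denoting the derivative in $\varrho=\log r$,
\[
\|s_*\|_{L^2}^2=\frac\pi2\int(\dot\vartheta+\sin\vartheta\cos\vartheta)^2d\varrho=\pi+\frac\pi2\int(\dot\vartheta-\sin\vartheta\cos\vartheta)^2d\varrho .
\]
The last integral vanishes for $\vartheta=\arctan e^\varrho$. Cutting off the exponentially small tails of this function and translating in $\varrho$, we obtain an allowed $\vartheta$ for which the integral is as small as we wish.
\end{proof}

Let $J=[-1,T+1]$. Fix real $\chi_0,\chi\in C_c^\infty(\R)$ such that $\chi_0=1$ on $[0,T]$, $\operatorname{supp}\chi_0\subset J$, and $\chi=1$ on $J$. Our Fourier convention is $g(t)=\int e^{it\omega}\hat g(\omega)\,d\omega$. We use a weighted Wiener algebra of Beurling type \cite{Do}. The weight is adapted to $\mathcal B$, so that a single fixed point argument gives $C^\infty$ regularity.

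\begin{lemma}\label{lem:weight}
There is an even continuous function $w\ge1$, with $w(0)=1$ and $w(\omega+\omega')\le w(\omega)w(\omega')$, that grows faster than every power and satisfies
\[
\sup_{g\in\mathcal B\cup\{\chi_0,\chi,t\chi\}}\big\|(1+|\omega|)^2w\,\hat g\big\|_{L^1\cap L^\infty}<\infty .
\]
\end{lemma}
\begin{proof}
Let $w_0=1$ and $w_n=(1+|\omega|/R_n)w_{n-1}$. Choose $R_n\ge2^n$ so large that
\[
\|(1+|\omega|)^3w_{n-1}\hat g\|_{L^1\cap L^\infty}\le2^{-n}R_n
\]
for all the functions $g$ concerned. Each factor $1+|\omega|/R_n$ is submultiplicative, and the $n$th step increases the norm in the statement by at most $2^{-n}$. Take $w=\lim w_n$.
\end{proof}

Let $G=\{|k|\ge1\}$. For $k\in G$ and $g(t)=g_\infty+\int e^{it\omega}\hat g(\omega)\,d\omega$ with $g_\infty\in\C$, define
\[
\|g\|_k=|g_\infty|+\int W_k|\hat g|\,d\omega,\qquad W_k(\omega)=\Big(1+\frac{|\omega|}{|k|^2}\Big)^2w(\omega).
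\]
Write $\|g\|=\|g\|_1$, and let $\A$ be the space of $g$ with $\|g\|<\infty$. Each $\|\cdot\|_k$ is a Banach algebra norm on $\A$, is invariant under complex conjugation, and dominates the supremum norm. Moreover,
\begin{equation}\label{compare}
\|g\|_k\le\max\big(1,|k'|/|k|\big)^4\,\|g\|_{k'} .
\end{equation}
Let $X$ be the Banach algebra of even continuous maps $F:G\to\A$ with
\[
\|F\|_X=\sup_{k\in G}\|F(k)\|_k<\infty .
\]
It contains $\A$ as the constant maps.

Let $Y$ be the closed subspace of all $f\in\A$ supported in $J$. Since $w$ grows faster than every power, $Y\subset C_c^\infty(\R)$. From $\hat f=\hat\chi*\hat f$ we get
\begin{equation}\label{Linf}
\|W_1\hat f\|_{L^\infty}\le\|W_1\hat\chi\|_{L^\infty}\|f\|,\qquad f\in Y .
\end{equation}

We now turn $f\in Y$ into scattering data. Write $4k^2=\omega+i\eta$, so that $\omega=\Omega(k)$. For even $g$,
\begin{equation}\label{jac}
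\int g\,dk=\iint g\,\frac{d\omega\,d\eta}{32|k|^2}.
\end{equation}
Fix a nonzero $\beta\in C_c^\infty((4,5))$ with $\beta\ge0$. Let $\langle\omega\rangle=(1+\omega^2)^{1/2}$ and
\[
m(\omega)=\frac1{8\pi}\int\frac{\beta'(r)\,dr}{(r^2+\omega^2/\langle\omega\rangle^2)^{1/2}}=\frac1{8\pi}\int\frac{r\beta(r)\,dr}{(r^2+\omega^2/\langle\omega\rangle^2)^{3/2}} .
\]
The function $m$ is bounded above and below by positive constants and has bounded derivatives. Define
\begin{equation}\label{sigma}
\sigma_f(k)=|k|^2\,\frac{\hat f(\omega)}{m(\omega)}\,\beta'\Big(\frac\eta{\langle\omega\rangle}\Big),\qquad p_+(k)=\sigma_f(k)\,\chi(t)e^{it\Omega(k)}\in\A .
\end{equation}
On the support of $\sigma_f$ we have $\langle\omega\rangle\le|k|^2\le2\langle\omega\rangle$. So $\sigma_f$ is an even Schwartz function supported in $G$. The map $p_+:G\to\A$ is continuous, because translations act continuously on $L^1(W_1d\omega)$. Finally, let
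\[
\mathcal Tg(k)=\frac1\pi\int_G\frac{k^2}{k^2-k'^2}\,g(k')\,dk',
\]
and let $\bar{\mathcal T}$ have the conjugate kernel. In the rest of this section, $C$ denotes constants independent of $f$.

\begin{lemma}\label{lem:tail}
For $f\in Y$ we have $\|\sigma_f\|_{L^2}\le C\|f\|$ and
\begin{equation}\label{moments}
\int p_+\,dk=0,\qquad\frac1\pi\int\frac{p_+}{|k|^2}\,dk=f .
\end{equation}
Moreover, for $F\in X$,
\begin{equation}\label{key}
\|\mathcal T[p_+F]\|_X+\int_G\frac{\|p_+(k)F(k)\|}{|k|^2}\,dk\le C\|f\|\,\|F\|_X .
\end{equation}
The same bound holds with $\bar{\mathcal T}$ and $\bar p_+$.
\end{lemma}
\begin{proof}
For \eqref{moments}, fix $t$, use \eqref{jac}, and integrate in $\eta$ first. The first identity follows from $\int\beta'=0$. The second follows from the definition of $m$ and from $\chi f=f$.

Let $\rho(k)=|k|^2\|p_+(k)\|_k$. Since $|\Omega|\le4|k|^2$,
\[
\|\chi e^{it\Omega(k)}\|_k\le W_k(\Omega(k))\,\|\chi\|\le25\,w(\omega)\|\chi\| .
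\]
Hence $\rho\le CW_1(\omega)|\hat f(\omega)|$, and $\rho$ vanishes unless $4\langle\omega\rangle\le\eta\le5\langle\omega\rangle$. By \eqref{Linf} and \eqref{jac},
\begin{equation}\label{rho}
\|\rho\|_{L^1}+\|\rho\|_{L^\infty}\le C\|f\| .
\end{equation}
This bounds $\|\sigma_f\|_{L^2}$, as $|\sigma_f|\le\rho$. It also bounds the second term in \eqref{key}, because $\|p_+F(k)\|\le|k|^2\rho(k)\|F\|_X$ by \eqref{compare}.

For the first term, let $k,k'\in G$. Let $r_+\ge r_-\ge1$ be the larger and the smaller of $|k|$ and $|k'|$, and let $d=\min(|k-k'|,|k+k'|)$. Then $|k^2-k'^2|\ge r_+d$ and $r_+\le r_-+d$. By \eqref{compare},
\[
\frac{|k|^2}{|k^2-k'^2|}\,\|p_+F(k')\|_k\le\frac{r_+^2}{r_-^2}\,\frac{\rho(k')}{|k^2-k'^2|}\,\|F\|_X\le\Big(1+\frac1d\Big)\rho(k')\|F\|_X .
\]
By \eqref{rho}, the integral in $k'$ is at most $C\|f\|\|F\|_X$. Continuity in $k$ follows because the singularities of the kernel are integrable and the integrals converge at infinity locally uniformly in $k$.
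\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:design}]
We take
\begin{equation}\label{s}
s(k)=a^{-1}s_*(k/a)+\sigma_f(k)
\end{equation}
with $a>0$ small and $f\in Y$ to be determined.

\emph{Step 1: the core.} Let $Z$ be the space of triples $(u_-,v_-,H)$, where $u_-,v_-:\D\to\A$ are continuous, $u_-$ is even, $v_-$ is odd, and $H\in\A$. For $\zeta\in\D$ and $a\ge0$, put
\[
p_-(\zeta)=s_*(\zeta)\exp\big(ia^2\Omega(\zeta)\,t\chi(t)\big)\in\A .
\]
Define an $\A$-linear operator on $Z$ by
\[
\mathcal P_a(u_-,v_-,H)=\Big(u_-+\Ca[p_-v_-]-H,\ \ v_--\bar\Ca[\bar p_-u_-],\ \ \frac1\pi\int_\D\bar p_-u_-\,d\zeta\Big).
\]
It is continuous in $a$, and $\mathcal P_a=\mathcal P_0+O(a^2)$.

We show that $\mathcal P_0$ is invertible. First replace $\A$ by $\C$, so that $\mathcal P_0$ is a compact perturbation of the identity. A null vector extends to a bounded solution $\phi=u_-+jv_-$ of \eqref{dirac} on $\C$. By parity it satisfies $\int s_*j\phi=0$, so it vanishes by Lemma \ref{lem:one}(a),(b). Thus the scalar operator has a bounded inverse. Testing against functionals on $\A$ shows that this inverse acts with the same bound on finite sums of scalar triples times elements of $\A$. Such sums are dense in $Z$, which proves the claim.

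So $\mathcal P_a$ is invertible for $0\le a\le a_0$, for some $a_0\le\frac12$. By Lemma \ref{lem:core},
\begin{equation}\label{Pinv}
\mathcal P_a^{-1}(0,0,1)=(u_*,v_*,0)+O(a^2).
\end{equation}

\emph{Step 2: the Neumann series.} We look for a solution of \eqref{uv} of the form
\begin{equation}\label{ansatz}
(u,v)=\begin{cases}\big(\ell+k^{-2}U,\ V/\bar k\big),&|k|\ge1,\\[2pt]a^{-1}(u_-,v_-)(k/a),&|k|\le a,\end{cases}
\end{equation}
with $U,V\in X$. Given $U$ and $V$, define for $\zeta\in\D$
\begin{equation}\label{incoming}
\begin{gathered}
h_1(\zeta)=\ell+\frac1\pi\int_G\frac k{\bar k}\,\frac{p_+V}{k^2-a^2\zeta^2}\,dk,\qquad h_2(\zeta)=-\frac{a\bar\zeta}\pi\int_G\frac{\bar p_+(\ell+k^{-2}U)}{\bar k^2-a^2\bar\zeta^2}\,dk,\\
h_3=1-\frac1\pi\int_G\frac{\bar p_+U}{k^2}\,dk .
\end{gathered}
\end{equation}
By \eqref{key}, $(h_1,h_2,h_3)\in Z$. Set
\begin{equation}\label{inner}
(u_-,v_-,H)=\mathcal P_a^{-1}(ah_1,ah_2,h_3),
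\end{equation}
and impose
\begin{equation}\label{outer}
\begin{aligned}
U&=-\mathcal T\Big[\frac k{\bar k}\,p_+V\Big]-\frac a\pi\int_\D\frac{k^2\zeta\,p_-v_-}{k^2-a^2\zeta^2}\,d\zeta,\\
V&=\bar{\mathcal T}\big[\bar p_+(\ell+k^{-2}U)\big]+\frac1\pi\int_\D\frac{\bar k^2\,\bar p_-u_-}{\bar k^2-a^2\bar\zeta^2}\,d\zeta .
\end{aligned}
\end{equation}
After substituting \eqref{incoming} and \eqref{inner}, this is a linear equation
\[
(U,V)=\mathcal M+\mathcal L(U,V)\qquad\text{in }X\times X .
\]
Every term of $\mathcal L$ contains exactly one factor $p_+$ or $\bar p_+$. So $\mathcal L$ is real-linear in $f$, and \eqref{key} gives $\|\mathcal L\|\le C\|f\|$ uniformly in $a$. The term $\mathcal M$ is affine in $f$ and in $\ell$. Both depend continuously on $a\in[0,a_0]$ in norm, since $k^2/(k^2-a^2\zeta^2)$ is continuous in $a$ uniformly on $G\times\D$. For small $\|f\|$ the solution is
\[
(U,V)=\sum_{n\ge0}\mathcal L^n\mathcal M .
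\]
It is $C^1$ in $f$, and it is continuous in $(f,a,\ell)$ together with its derivative in $f$.

\emph{Step 3: cancellation of $H$.} Let $[\,\cdot\,]_3$ denote the third entry of an element of $Z$. For $a>0$,
\[
h:=\frac Ha=\big[\mathcal P_a^{-1}(h_1,h_2,0)\big]_3+\frac{h_3}a\,\big[\mathcal P_a^{-1}(0,0,1)\big]_3 .
\]
By \eqref{Pinv}, the last term and its derivative in $f$ are $O(a)$. Thus $h=h(f,a,\ell)\in\A$ and $\partial_fh$ extend continuously to $a=0$.

Let $a=0$ and $\|\ell\|\le1$. Then $h_1$ does not depend on $\zeta$, and $h_2=0$. Since $\mathcal P_0(0,0,-h_1)=(h_1,0,0)$, we get $h=-h_1$. The last term in the equation for $V$ equals $h_3$, so $V=1+O(\|f\|)$ in $X$. By \eqref{key} and \eqref{moments},
\begin{equation}\label{lin}
h(f,0,\ell)=-\ell-\frac1\pi\int_G\frac{p_+V}{|k|^2}\,dk=-\ell-f+O(\|f\|^2).
\end{equation}
Consider the equation in $Y$
\begin{equation}\label{fix}
f-\chi_0\big(f+h(f,a,\ell)\big)=0 .
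\end{equation}
By \eqref{lin}, it holds at $(f,a,\ell)=(0,0,0)$, and there the derivative of its left-hand side in $f$ is the identity. By the implicit function theorem, \eqref{fix} has a solution for all small $a\ge0$ and $\|\ell\|$, and $\|f\|\to0$ as $(a,\ell)\to0$.

The set $\mathcal B$ is bounded in $\A$ by Lemma \ref{lem:weight}. We may therefore fix $a>0$ and $c_0>0$ so that, for $\ell\in c\mathcal B$ and $c\le c_0$, the solution exists and $\|\sigma_f\|_{L^2}^2<\epsilon/2$. The two terms of \eqref{s} have disjoint supports, so $\|s\|_{L^2}^2<\pi+\epsilon$. Since $\chi_0=1$ on $[0,T]$, equation \eqref{fix} gives $H(t)=0$ for $t\in[0,T]$.

\emph{Step 4: verification.} Evaluate all elements of $\A$ at a time $t\in[0,T]$, where $\chi=1$. Then $p=e^{it\Omega}s$ equals $p_+$ on $G$, equals $a^{-1}p_-(k/a)$ for $|k|\le a$, and vanishes elsewhere. Define $u,v$ on these two sets by \eqref{ansatz}. They are bounded and continuous.

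By \eqref{parity}, the system \eqref{outer} is the first two equations of \eqref{uv} on $G$. Also by \eqref{parity}, $h_1(\zeta)$ and $h_2(\zeta)$ are the values at $k=a\zeta$ of $\ell-\Ca[p_+v]$ and $\bar\Ca[\bar p_+u]$. Since $H(t)=0$, the first two entries of \eqref{inner} give the same two equations for $|k|\le a$. We use these equations to extend $u$ and $v$ to $\C$. Finally, by the third entry of \eqref{inner} and by \eqref{moments},
\[
\frac1\pi\int\bar pu\,dk=h_3+\frac1\pi\int_G\bar p_+(\ell+k^{-2}U)\,dk=1+\frac\ell\pi\int\bar p_+\,dk=1 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

We may assume $\epsilon\le\pi$.

\begin{lemma}\label{lem:real}
Let $\lambda:[0,T]\to\C$ be admissible. Suppose that $s$ satisfies the conclusion of Proposition \ref{prop:design} with $\ell=-i\lambda$ on $[0,T]$. Then $q=\mathcal R(e^{it\Omega}s)$ is an even Schwartz class solution on $\C\times[0,T)$ of mass less than $\pi+\epsilon$, and \eqref{eq:A} holds with $T_0=0$.
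\end{lemma}
\begin{proof}
The potential $p=e^{it\Omega}s$ is even and $\|p\|_{L^2}^2<2\pi$. Its set of exceptional points is symmetric and has at most one element by Lemma \ref{lem:one}(c). So only $z=0$ can be exceptional.

For $t<T$, the function $u+jv$ is a bounded solution of \eqref{dirac} with limit $\ell(t)\ne0$ at infinity. By Lemma \ref{lem:one}(b), $z=0$ is not exceptional. Thus $\mu=(u+jv)\ell^{-1}$ at $z=0$, and \eqref{R} and \eqref{uv} give
\[
q(0,t)=-\frac i{\ell(t)}=\frac1{\lambda(t)} .
\]
By Proposition \ref{prop:IST}(b), $q$ is a Schwartz class solution on $\C\times[0,T)$ of mass $\|s\|_{L^2}^2$.

For $t=T$, the function $u+jv$ is a zero mode; it is nonzero by the normalization in \eqref{uv}. So Proposition \ref{prop:profile} applies with $\xi\equiv0$. The scale that it provides is $1/q(0,t)=\lambda(t)$. This gives \eqref{eq:A} near $T$. On compact subintervals of $[0,T)$, both $q$ and $Q_\lambda$ are bounded.
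\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Extend $\lambda$ to a function in $C_c^\infty(\R)$. The last assertion of the theorem follows from Proposition \ref{prop:design} with $\mathcal B=\{-i\lambda\}$ and Lemma \ref{lem:real}.

To realize $\lambda$ itself, put
\[
\lambda_r(t)=r^{-1}\lambda\big(T+r^2(t-T)\big),\qquad0<r\le1 .
\]
Each $\lambda_r$ is admissible on $[0,T]$. Since $\lambda(T)=0$, the set $\mathcal B=\{-i\chi_0r^{-1}\lambda_r:0<r\le1\}$ is bounded in $\Sch(\R)$, and $-i\chi_0\lambda_r\in r\mathcal B$. So for small $r$, Proposition \ref{prop:design} and Lemma \ref{lem:real} give a solution $q_r$ on $\C\times[0,T)$ that satisfies \eqref{eq:A} with $\lambda_r$. Then
\[
q(z,t)=r^{-1}q_r\big(z/r,\ T+(t-T)/r^2\big)
\]
is a solution of the same mass for $(1-r^2)T\le t<T$, and it satisfies \eqref{eq:A} with $\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

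The initial datum may have an exceptional point. We remove it with the pseudo-conformal symmetry used in \cite{Oz}. For $b>0$, let
\begin{equation}\label{pc}
\tilde q(z,t)=\frac1{1-bt}\exp\Big(-\frac{ib(x^2-y^2)}{4(1-bt)}\Big)\,q\Big(\frac z{1-bt},\frac t{1-bt}\Big).
\end{equation}
This is a Schwartz class solution with the same mass as $q$, and it blows up at $\tilde T=T/(1+bT)$. On $[0,\tilde T]$, the factor $1-bt$ stays positive.

\begin{lemma}\label{lem:chirp}
If $b$ is large, then $\tilde q_0=\tilde q(\cdot,0)$ has no exceptional point.
\end{lemma}
\begin{proof}
For $\varphi\in\Sch$ and $k\in\C$, the dispersive estimate gives
\[
\Big|\int e^{-ib(x^2-y^2)/4}e_{-k}(z)\varphi(z)\,dz\Big|\le Cb^{-1}\|\hat\varphi\|_{L^1}.
\]
So Lemma \ref{lem:osc} applies along any sequence $(b_n,k_n)$ with $b_n\to\infty$. Hence, for large $b$, the operators $K_k$ associated with $\tilde q_0$ satisfy $\|K_k^2\|<1$ for all $k$.
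\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $b$ as in Lemma \ref{lem:chirp}, and let $s=\mathcal R\tilde q_0$. Apply Proposition \ref{prop:IST} with $\tilde q_0$ in the role of the scattering data. It shows that $s\in\Sch$, that $\|s\|_{L^2}^2=\|\tilde q_0\|_{L^2}^2<2\pi$, and that Problem \ref{prob} with potential $s$ is solvable for every $z$. By Lemma \ref{lem:one}(b), $s$ has no exceptional point. Proposition \ref{prop:IST}(c) then gives $\mathcal Rs=\tilde q_0$.

The times at which $e^{it\Omega}s$ has an exceptional point form a closed set that does not contain $0$. Let $T'$ be the first positive one, with $T'=\infty$ if there is none. Then $\mathcal R(e^{it\Omega}s)$ is a Schwartz class solution on $\C\times[0,T')$. By uniqueness it agrees with $\tilde q$ where both are defined. Since $\tilde q$ blows up at $\tilde T$, we have $T'\le\tilde T$. By Proposition \ref{prop:profile}, this solution is unbounded as $t\to T'$, so $T'=\tilde T$. The same proposition gives \eqref{eq:B} for $\tilde q$, with functions $\tilde\xi$ and $\tilde\lambda$.

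It remains to invert \eqref{pc}. With $\kappa=1-bt$ and $\tau=t/\kappa$,
\[
q(z,\tau)=\kappa\,e^{i\Phi(z)}\,\tilde q(\kappa z,t),\qquad\Phi(z)=\tfrac14b\kappa(x^2-y^2).
\]
Set $\xi(\tau)=\tilde\xi(t)/\kappa$ and $\lambda(\tau)=e^{-i\Phi(\xi(\tau))}\tilde\lambda(t)/\kappa$. These functions are smooth up to $\tau=T$, $\lambda$ is admissible, and $q(\xi(\tau),\tau)=1/\lambda(\tau)$. Moreover,
\[
q(z,\tau)=e^{i(\Phi(z)-\Phi(\xi))}Q_\lambda(z-\xi)+O(1).
\]
The exponential differs from $1$ by at most $C|z-\xi|$, and $|z-\xi|\,|Q_\lambda(z-\xi)|\le\frac12$. This proves \eqref{eq:B}. If $q$ is even, then so are $\tilde q_0$ and $s$, and $\xi\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{eq:B}, $\|q(\cdot,t)\|_{L^\infty}=|\lambda(t)|^{-1}+O(1)$. Either $\lambda$ vanishes at $T$ to a finite order $n\ge1$, or it vanishes to infinite order. This gives the alternative in (i). The existence statement follows from Theorem \ref{thm:A} with $\lambda=c(T-t)^n$, $c>0$.

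For (ii), take a locally finite smooth partition of unity $(\varphi_n)$ on $[0,T)$ with compact supports, and put $\lambda=\sum\delta_n\varphi_n$. If the numbers $\delta_n>0$ are small enough, then $\lambda$ is admissible and $\lambda\le1/\Gamma$. Apply the last assertion of Theorem \ref{thm:A} with $c\le1$.

For (iii), take $\lambda(t)=\exp(-(1+i)/(T-t))$.
\end{proof}

\end{document}
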